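# Costello's Period Conjecture to All Loop Orders in Genus Zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Four-dimensional Chern–Simons theory, with boundary conditions at the simple zeros and double poles of a rational one-form $\omega$, corresponds classically to an integrable sigma model on $G^N$. We prove that several predictions of this correspondence survive quantization to all orders in $\hbar$. For every simple $G$ and every $N$, the integrable locus in the space of couplings has a unique deformation on which Lüscher's non-local conservation law holds. The deformed locus consists exactly of the models with one conserved stress tensor for each zero of $\omega$. It is preserved by the renormalization group, and the flow on it is linear in corrected periods of $\omega$. This is the all-loop form, in genus zero, of a conjecture of Costello.

## 1. Introduction

This paper studies the quantization of the two-dimensional side of a classical bulk-boundary correspondence. We show that integrability and the linear motion of periods, both suggested by the bulk, hold to all orders of perturbation theory.

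### 1.1. Background

Rabinovich [Rab22] recovers the classical observables of a Poisson Batalin–Vilkovisky (BV) theory from the bulk-boundary system of Butson and Yoo [BY16]. He proposes the bulk as a tool for quantization and asks, for Chern–Simons theory with its chiral boundary condition, whether the correspondence persists at the quantum level. That boundary theory is conformal. The question becomes sharper when the couplings run, because a bulk which is topological along the surface predicts how they run.

The main examples are due to Costello and Yamazaki [CY19]; see [BSV26] for a homological account. They place four-dimensional Chern–Simons theory on the product of a surface with a curve. The curve carries a one-form $\omega$ with double poles and simple zeros. One imposes a Dirichlet condition at each pole, and a chiral or antichiral condition at each zero. In genus zero we may write

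$$
\omega=\varphi(u)\,du,\qquad 
\varphi(u)=\frac{\prod_{a=1}^{2N}(u-u_a)}{\prod_{r=1}^N(u-z_r)^2}
=1+\sum_r\Big(\frac{k_r}{u-z_r}+\frac{\ell_r}{(u-z_r)^2}\Big).
$$

Let $\mathcal M$ be the affine variety of distinct points $u_a,z_r$ with $z_1=0$. Put $\sigma_a=1$ for $a\le N$ and $\sigma_a=-1$ for $a>N$.

The two-dimensional theory is the coupled model of Delduc, Lacroix, Magro and Vicedo [DLMV19]. It belongs to the family

$$
S=\int\sum_{r,s}\rho_{rs}\langle g_r^{-1}\partial g_r,\;g_s^{-1}\bar\partial g_s\rangle+\sum_r k_r\,\mathrm{WZ}(g_r),\qquad g_r\in G. \tag{1.1}
$$

Let $\mathcal C$ be the space of complex couplings $(\rho,k)$ with $\rho+\rho^T$ invertible. The models $S_\omega$ have couplings $(\rho(\omega),k)$, recalled in Section 3.1. They form a locus of codimension $(N-1)^2$ in $\mathcal C$.

Set $\Pi_a=\int^{u_a}\omega$. The residues $k_r$ and the differences $\Pi_a-\Pi_b$ give local coordinates on $\mathcal M$. Let $\partial_a$ be the vector field which fixes $k$ and satisfies $\partial_a(\Pi_b-\Pi_c)=\delta_{ab}-\delta_{ac}$. Costello conjectured that the one-loop renormalization group flow is proportional to $\sum_a\sigma_a\partial_a$ [Der21]. In genus zero this is known [DLSS21, LW24].

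### 1.2. Statement and Interpretation of Results

In Section 3 we quantize the family (1.1), preserving its symmetries. Up to equivalence, every such quantization is a member of this family with couplings in $\mathcal C(\mathbb C[[\hbar]])$. The flow towards the infrared is a vector field $\beta=\hbar\beta_1+\hbar^2\beta_2+\cdots$ on $\mathcal C$.

Two classical features of $S_\omega$ enter the theorem. First, each zero $u_a$ has its own conserved stress tensor $T_a$. Second, the Noether current $K$ of the diagonal right action satisfies

$$
dK^{(1)}+\tfrac12\,\mathsf N[K\wedge K]=0 \tag{1.2}
$$

for a local one-form $K^{(1)}$. Here $\mathsf N$ is the ordinary product in the classical theory and a normal product in the quantum theory. We call (1.2) *Lüscher's identity*. It is the local form of the conservation of the first Yangian charge, $\int K^{(1)}+\frac12\iint_{x<y}[K(x),K(y)]$.

**Theorem 1.1.** *Let $\mathfrak g$ be simple, with dual Coxeter number $h^\vee$, and let $N\ge1$. There is a series $\hat\rho(\omega)=\rho(\omega)+\hbar\rho_1(\omega)+\cdots$, with coefficients regular on $\mathcal M$, having the following properties.*

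1. *For a member of the quantized family with classical limit $S_\omega$, the following are equivalent:*
   - *(a) its couplings are $(\hat\rho(\omega'),k(\omega'))$ for a formal deformation $\omega'$ of $\omega$;*
   - *(b) Lüscher's identity holds to all orders;*
   - *(c) every $T_a$ extends to a current conserved to all orders;*
   - *(d) some $T_a$ extends to a current conserved to all orders.*
2. *The vector field $\beta$ is tangent to the locus in (a) and fixes every $k_r$.*
3. *There are commuting vector fields $v_a=\partial_a+O(\hbar)$ on $\mathcal M$, with regular coefficients, which fix $k$ and satisfy*
$$
\sum_a v_a=0,\qquad \beta=\hbar h^\vee\sum_a\sigma_a v_a .
$$

The one-forms dual to the $v_a$ are closed along the fibers of $k$. Their integrals are corrected periods $\hat\Pi_a-\hat\Pi_b$. If $t$ is the logarithm of the length scale, the entire perturbative flow is therefore

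$$
\frac{dk_r}{dt}=0,\qquad \frac{d}{dt}\big(\hat\Pi_a-\hat\Pi_b\big)=\hbar h^\vee(\sigma_a-\sigma_b).
$$

Regularity is essential in (3), since any nonvanishing vector field can be straightened locally. The theorem gives $2N-2$ first integrals besides the $k_r$, whose differentials at fixed $k$ are algebraic at every order.

The vector fields $v_a$ have a bulk interpretation. Because the bulk is topological along the surface, one expects to be able to translate and dilate the boundary condition at each zero separately. We construct these operations in the quantum theory. The translation is generated by $T_a$, and the dilation moves the couplings by $\sigma_a\hbar h^\vee v_a$.

**Corollary 1.2.** *On the locus $k=0$ the flow is two-loop exact: after a formal change of couplings with regular coefficients, $\hat\Pi_a-\hat\Pi_b$ has no terms of order $\hbar^2$ or higher.*

### 1.3. Theorem 1.1 and Earlier Work

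The one-loop flow was computed in [DLSS21] and related to periods in [LW24]. Other one-loop treatments include [Lev23, LLW25, AY26].

Hoare, Levine and Tseytlin [HLT19] proposed that integrable models remain renormalizable at higher loops once their geometry is corrected. Levine and Tseytlin [LT21] verified two-loop stability of (1.1) for $N=2$. A description of the higher-loop flow in terms of $\omega$ is posed as an open problem in [Lac23, LW24]. Costello and Liniado [CL26] use holography to propose an all-order flow in the planar limit, and test it at one and two loops. Theorem 1.1 holds at finite rank and assumes no duality.

For $N=1$, conservation of the non-local charge follows from the operator counting of Lüscher [Lüs78]; see also [GW80]. Two other ideas that we use have close precedents. The product of two conserved currents, modulo total derivatives, is that of Smirnov and Zamolodchikov [SZ17]. Bajnok, Balog, Ito, Satoh and Tóth [BBIST16] used additional stress tensors to control the couplings of the homogeneous sine-Gordon model.

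### 1.4. Why Are There No Anomalies?

For $N\geq2$, operator counting allows $(N-1)^2$ anomalies in (1.2). This is also the codimension of the integrable locus. We show that (1.2) cuts out the locus transversally, so the anomalies can only move it. Differentiating (1.2) with respect to position-dependent couplings then gives a map $Y$ on local operators, which plays the role of the Yangian generator. An anomaly in the conservation of $T_a$ would lie in the kernel of $Y$, and that kernel vanishes in the relevant weight.

Our results are formal in $\hbar$ and concern local operators. We do not construct charges on a Hilbert space or quantize the four-dimensional theory. We also do not treat higher genus or give a closed formula for the corrections.

### 1.5. Plan of the Paper

Section 2 sets up renormalized products. Section 3 describes the classical models and quantizes them. Section 4 proves Theorem 1.1 and Corollary 1.2.

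### 1.6. Conventions

- The surface is $\mathbb C$, with coordinate $x$, and $\mathcal D=\mathbb C[\partial,\bar\partial]$. We identify two-forms with functions using $dx\wedge d\bar x$. The symbol $\int$ includes the factor $i/2\pi$.
- The functional integral has weight $e^{S/\hbar}$. The pairing on $\mathfrak g$ is the Killing form divided by $2h^\vee$.
- $\mathrm{DR}$ denotes the de Rham complex of a $\mathcal D$-module.
- A *singlet* is an element invariant under $\mathrm{Aut}(\mathfrak g)$. An *adjoint* is an invariant $\mathfrak g$-valued element. There are no invariant tensors of rank one. Those of ranks two and three are the multiples of $\langle\cdot,\cdot\rangle$ and $\langle[\cdot,\cdot],\cdot\rangle$; the outer automorphism excludes the symmetric cubic tensor in type $A$.
- The indices $i,i',l$ range over $1,\dots,N$, the index $j$ over $N+1,\dots,2N$, and $a,b,c$ over both sets. We put $u_{ab}=u_a-u_b$.

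## 2. Background on Renormalized Products

We use the Euclidean form of Epstein–Glaser renormalization [EG73, Kel09]. Identity (2.1) below is the anomalous Ward identity, whose $L_\infty$ form is known [Hol08, FR13, Frö19]. We prove the versions that we need.

### 2.1. Local Functionals and Their Products

Let $U$ be a vector space with a nondegenerate symmetric pairing. Consider a $U$-valued field $\phi$ with action $S_2=\int\langle\partial\phi,\bar\partial\phi\rangle$ and antifield $\phi^*$. Let $\mathcal V$ be the algebra of differential polynomials in $\phi,\phi^*$, with power series dependence on $\phi$ itself.

The antifield has cohomological degree $-1$. We assign *weights* $(0,0)$ to $\phi$, $(1,1)$ to $\phi^*$, $(1,0)$ to $\partial$, and $(-1,0)$ to $x$ and $dx$, with conjugate assignments for $\bar\partial,\bar x,d\bar x$. Thus $\int$ has weight $(-1,-1)$.

In each polynomial degree, $\mathcal V/\mathbb C$ is a free $\mathcal D$-module, because it is a graded summand of a tensor power of a free module. Local functionals $\int fA$ form the space $C_c^\infty\otimes_{\mathcal D}\mathcal V$.

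Put $\square=-2\partial\bar\partial$, and let $Q$ be the derivation with $Q\phi^*=\square\phi$. The propagator is $\Delta=\frac12\log|x|^2$, tensored with the inverse pairing. It satisfies $\square\Delta=-\delta$. For functionals with disjoint supports, let $\star$ be the product followed by all mutual contractions with $\hbar\Delta$. The operator $Q$ is a derivation of $\star$.

Let $\gamma$ be a graph without tadpoles, with edges labelled by operators $D_e\in\mathcal D$. Set

$$
t_\gamma(\mathbf s)=\prod_e D_e\big(|x|^{2s_e}\Delta\big)(x_e),
$$

where $x_e$ is the difference of the endpoints of $e$. This continues to a meromorphic family of distributions with poles on affine hyperplanes [Spe68, Ati70]. Following Speer, take the constant term at zero in each variable in turn, and average over all orderings. Call the result $t_\gamma$. This operation evaluates holomorphic germs at zero, and it is multiplicative on germs in disjoint sets of variables.

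Inserting $t_\gamma$ into Wick's formula defines graded symmetric products $\mathsf T(F_1\cdots F_n)$. They respect integration by parts, since $t_\gamma(\mathbf s)$ obeys the Leibniz rule. They also have the following properties.

- **(T1)** $\mathsf T(F)=F$. If the inputs form two groups with disjoint supports, then $\mathsf T(\mathbf F\mathbf F')=\mathsf T(\mathbf F)\star\mathsf T(\mathbf F')$.
- **(T2)** An edge whose removal disconnects a graph carries the unrenormalized propagator.
- **(T3)** $\mathsf T$ commutes with translations, rotations and $O(U)$. Each $t_\gamma$ is a generalized eigenvector of dilations, of its naive degree.

The first two follow from multiplicativity. For the last assertion, the Euler operator acts on $t_\gamma(\mathbf s)$ by the naive degree, plus $2\sum s_e$, plus a nilpotent operator. A sufficiently high power of $\sum s_e$ kills the constant term.

### 2.2. Ward Identities and the Normal Product

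Let $\chi$ be a cutoff function equal to one near the origin, and let $\mathrm{CT}$ denote the constant term at $s=0$.

**Lemma 2.1.** *There are unique formal series $q(F)=\sum_{n\ge1}q_n(F,\dots,F)/n!$ and $\mathsf N_F(A,B)$, whose terms are translation-invariant polydifferential operators over $\mathbb C[[\hbar]]$, such that*

$$
Q\,\mathsf T(e^{F/\hbar})=\hbar^{-1}\,\mathsf T\big(q(F)\,e^{F/\hbar}\big), \tag{2.1}
$$

$$
\mathrm{CT}\iint f(x)\chi(y)\,s|y|^{2s-2}\;\mathsf T\big(A(x)B(x+y)e^{F/\hbar}\big)
=\mathsf T\Big(\Big(\int f\,\mathsf N_F(A,B)\Big)e^{F/\hbar}\Big) \tag{2.2}
$$

*for $A,B\in C^\infty\otimes\mathcal V$. They preserve weights, commute with $O(U)$, and have the following properties.*

1. *The $q_n$ form a shifted $L_\infty$ structure: $q'(F)q(F)=0$.*
2. *Modulo $\hbar$, we have $q(F)=QF+\frac12\{F,F\}$ and $\mathsf N_F(A,B)=AB$.*
3. *The operators $\partial,\bar\partial$ are derivations of $\mathsf N_F$. If $q(F)=0$, so is the differential $d_F$ defined by $q'(F)\int fA=\int f\,d_FA$.*

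*Proof.* The integral in (2.2) is defined for $\mathrm{Re}\,s\gg0$. It continues meromorphically, since the extra factor is one more edge. Away from $y=0$ the integrand is holomorphic and divisible by $s$. The constant term is therefore supported at $y=0$ and independent of $\chi$, and we may treat $(f,A,B)$ as a single input.

Expand either identity in $F$. Its $n$-th order determines the $n$-th unknown term from the earlier ones. Suppose that the inputs form two nonempty groups with disjoint supports. By (T1) and induction, the identity then holds without the unknown term. Hence the kernel of that term, as a distribution in the arguments of all test functions and fields, is supported on the small diagonal. Translation invariance makes it a polydifferential operator with constant coefficients, and (T3) makes it homogeneous and equivariant.

Let $W(F)=\hbar\log\mathsf T(e^{F/\hbar})$ be the sum over connected graphs. Then (2.1) reads $QW(F)=W'(F)q(F)$. Similarly, division by $\mathsf T(e^{F/\hbar})$ turns the right side of (2.2) into $W'(F)\int f\,\mathsf N_F(A,B)$. Since $W'(F)=1+O(F)$, no negative powers of $\hbar$ occur, and only trees contribute modulo $\hbar$. By (T2) these are computed using $\square\Delta=-\delta$ and $\lim_{s\to0}s|y|^{2s-2}=\delta$. This gives (2). Statement (1) follows from $Q^2=0$.

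For (3), apply $\partial_x$, $\partial_{\bar x}$ or $Q$ to (2.2) while $\mathrm{Re}\,s\gg0$. In the last case use (2.1). The terms in which $A$ and $B$ enter the same $q_n$ are supported at $y=0$, so $|y|^{2s-2}$ kills them. The remaining terms give the Leibniz rule. ∎

These are identities between polydifferential operators. We may therefore replace the coefficient functions by any commutative dg algebra $\mathcal F$ on which $\partial,\bar\partial$ act by commuting derivations, adding its differential to $q_1$. For a Maurer–Cartan element $F\in\mathcal F\otimes_{\mathcal D}\mathcal V$, the operation $\mathsf N_F$ induces a product on the cohomology of $\mathrm{DR}(\mathcal F\otimes\mathcal V)$. This product is natural in $\mathcal F$. We also write $d_F$ for $q'(F)$.

### 2.3. Linear Symmetries

Let $V$ be a linear combination of $\partial,\bar\partial,x\partial,\bar x\bar\partial$ and elements of $\mathfrak{so}(U)$. It acts on fields, preserving $S_2$, and dually on antifields. Put $F_V=\int\langle\phi^*,V\phi\rangle$. The variation $V\Delta$ is constant. Let $\partial_{V\Delta}$ denote self-contraction with it.

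**Lemma 2.2.** *We have*

$$
(V+\hbar\partial_{V\Delta})\,\mathsf T(e^{F/\hbar})=\hbar^{-1}\,\mathsf T\big((q'(F)F_V)\,e^{F/\hbar}\big). \tag{2.3}
$$

*For translations, rotations and elements of $\mathfrak{so}(U)$, it follows that $q'(F)F_V=VF$.*

*Proof.* Choose a cutoff $\psi$ equal to one near the support of $F$, and put $Z=\mathsf T(e^{F/\hbar})$. The functional $F_{\psi V}$ is linear in $\phi$. By (T2), its insertion acts on $Z$ as $F_{\psi V}+\hbar D$, where $D$ is the vector field $\delta\phi=\Delta(\psi V)^\dagger\phi^*$.

The quadratic functional $H=QF_{\psi V}$ is supported away from $F$. Its Hessian is $(\psi V)^\dagger\square+\square\psi V$. Using $\square\Delta=-\delta$, one finds that its single contraction with $Z$ is $([Q,D]-V)Z$, and its double contraction is $-\partial_{V\Delta}Z$. Thus

$$
[Q,F_{\psi V}+\hbar D]Z=H\star Z+\hbar(V+\hbar\partial_{V\Delta})Z.
$$

Comparison with the derivative of (2.1) in the direction $F_{\psi V}$ gives (2.3). The last assertion follows from (T3). ∎

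## 3. The Sigma Models and Their Quantizations

### 3.1. The Classical Theory

We use a form of the description in [LV21]. Let $R=(\mathbb C[\epsilon]/\epsilon^2)^N$, with basis $1_r,\epsilon_r$. Define a trace by $\tau(1_r)=k_r$ and $\tau(\epsilon_r)=1$. The form $\tau(ww')$ is nondegenerate.

Write $j_r=g_r^{-1}dg_r=j_r^+dx+j_r^-d\bar x$. Normalize the Wess–Zumino term by $\delta\mathrm{WZ}=-\frac12\int\langle g^{-1}\delta g,[j^+,j^-]\rangle$. Put

$$
X_r=\big((\rho^Tj^+)_r-\tfrac12k_rj_r^+\big)dx-\big((\rho j^-)_r+\tfrac12k_rj_r^-\big)d\bar x,
\qquad \mathcal J=\sum_r(j_r1_r+X_r\epsilon_r).
$$

Then $\delta S=\sum_r\int\langle g_r^{-1}\delta g_r,\,dX_r+[j_r\wedge X_r]\rangle$. The equations of motion therefore say that the $\mathfrak g\otimes R$-connection $\mathcal J$ is flat.

The components $\mathcal J^\pm$ take values in $\mathfrak g\otimes W_\pm$, where $W_\pm\subset R$ are the graphs of the two linear maps defining $X$. These subspaces are orthogonal and complementary. Consequently $\tau[\mathcal J^+,\mathcal J^-]=0$, and $K=\tau(\mathcal J)$ is the Noether current of the diagonal right action. The condition $\mathcal J^\pm\in\mathfrak g\otimes W_\pm$ is Ševera's boundary condition for Chern–Simons theory [Šev16], the non-chiral analogue of the example in [Rab22].

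For $\omega\in\mathcal M$, define

$$
z=\sum_r(z_r1_r+\ell_r\epsilon_r),\qquad \mathsf A_zw=zw-\tau(w)1,\qquad w_a=(z-u_a)^{-1}.
$$

The operator $\mathsf A_z$ is self-adjoint, and $\varphi(u)=1-\tau((z-u)^{-1})$. It follows that

$$
\tau(w_a)=1,\qquad \mathsf A_zw_a=u_aw_a,\qquad w_aw_b=\frac{w_a-w_b}{u_{ab}}\quad(a\ne b). \tag{3.1}
$$

The $w_a$ form an orthogonal basis, with $n_a:=\tau(w_a^2)=-\varphi'(u_a)\neq0$.

The coupling $\rho(\omega)$ is defined by $W_+=\mathrm{span}(w_i)$. This span is a graph because the Cauchy matrix $1/(z_r-u_i)$ is invertible. Write $\mathcal J=\sum_iJ_iw_i\,dx+\sum_jJ_jw_j\,d\bar x$. By (3.1), flatness becomes

$$
\bar\partial J_i=\sum_j\frac{[J_i,J_j]}{u_{ij}},\qquad 
\partial J_j=\sum_i\frac{[J_i,J_j]}{u_{ij}}. \tag{3.2}
$$

A primitive of $\omega$ is $u+\tau\log(u-z)$. At fixed $k$ we thus have $\delta\Pi_a=\tau(w_a\delta z)$. Varying the eigenvector equation gives $\tau(w_j\delta w_i)=\tau(w_iw_j\delta z)/u_{ij}$. Since $\delta S=\int\sum\tau(w_j\delta w_i)\langle J_i,J_j\rangle$, we obtain

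$$
\delta S_\omega=\int\sum_{i,j}\frac{\delta\Pi_i-\delta\Pi_j}{u_{ij}^2}\,\langle J_i,J_j\rangle. \tag{3.3}
$$

In particular, $\mathcal M\to\mathcal C$ is an immersion.

### 3.2. Classical Conserved Currents

The left-invariant local operators, modulo the equations of motion, form the polynomial algebra $\mathcal A_0$ on the components of $\partial^nj_r^+$ and $\bar\partial^nj_r^-$. For $S_\omega$ we use instead the generators $\partial^nJ_i$ and $\bar\partial^nJ_j$.

Put $C_{abc}=\langle[J_a,J_b],J_c\rangle$. The singlets of weights $(2,0)$ and $(1,1)$ are spanned by the $\langle J_i,J_{i'}\rangle$ and the $\langle J_i,J_j\rangle$, respectively. Those of weight $(2,1)$ have a basis consisting of the $\partial\langle J_i,J_j\rangle$ and the $C_{ii'j}$ with $i<i'$. From (3.2),

$$
\bar\partial\langle J_l,J_i\rangle=\sum_j\frac{u_{li}}{u_{lj}u_{ij}}\,C_{lij}. \tag{3.4}
$$

Define $T_a=\frac12n_a\langle J_a,J_a\rangle$. Then $T_i\,dx$ and $T_j\,d\bar x$ are closed. The formula for $\delta S$ shows that they are the Noether currents of the symmetries

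$$
\delta_a\mathcal J=d(J_aw_a)+[\mathcal J,J_aw_a].
$$

On shell, these satisfy

$$
\delta_aJ_b=\frac{[J_a,J_b]}{u_{ab}}\quad(b\ne a),\qquad \sum_i\delta_i=\partial,\qquad\sum_j\delta_j=\bar\partial. \tag{3.5}
$$

Hence $\delta_aT_b=0$ for $a\neq b$. For $O=\sum\theta_{ij}\langle J_i,J_j\rangle$, equation (3.5) gives

$$
\delta_lO=\partial\sum_j\theta_{lj}\langle J_l,J_j\rangle+\sum_{i\ne l}\sum_j\frac{\theta_{ij}u_{ij}^2-\theta_{lj}u_{lj}^2}{u_{li}u_{lj}u_{ij}}\,C_{lij}. \tag{3.6}
$$

We will use the following observation twice. If the numbers $\lambda_a$ are distinct, then

$$
O\longmapsto\sum_a\lambda_a\Big[J_a,\frac{\partial O}{\partial J_a}\Big]\quad\text{is injective on the span of the }C_{abc}. \tag{3.7}
$$

Indeed, this map preserves the degree in each $J_a$. At $J_a=J_b=e$ and $J_c=f$, for an $\mathfrak{sl}_2$-triple, the image of $C_{abc}$ is $(\lambda_a-\lambda_b)[e,[e,f]]\ne0$.

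**Lemma 3.1.** *The following hold in $\mathrm{DR}(\mathcal A_0)$ for every $S_\omega$.*

1. *Every closed function is constant.*
2. *The closed adjoint one-forms of weight $(0,0)$ are the multiples of $K$.*
3. *The closed singlet one-forms of weights $(1,0)$ and $(0,1)$ are spanned by the $T_i\,dx$ and the $T_j\,d\bar x$.*
4. *The closed singlet one-forms of weights $(2,0)$, $(1,1)$ and $(0,2)$ are exact.*

*Proof.* For (1), the part of lowest positive polynomial degree is killed by the free derivations $\partial,\bar\partial$ of $\mathbb C[\partial^nJ_i]\otimes\mathbb C[\bar\partial^nJ_j]$, and so vanishes.

Statement (2) follows from

$$
d\Big(\sum_ic_iJ_i\,dx+\sum_jc_jJ_j\,d\bar x\Big)=\sum_{i,j}\frac{c_j-c_i}{u_{ij}}[J_i,J_j].
$$

For the rest, write the form as $A\,dx+B\,d\bar x$, so that $\bar\partial A=\partial B$. In weight $(1,0)$, the quadratic terms force $B=0$, and (3.4) gives (3).

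In weight $(2,0)$, subtract an exact form so that $A$ is $\sum_{i<i'}c_{ii'}\langle J_i,\partial J_{i'}\rangle$ plus a cubic polynomial. Since $\bar\partial A$ has no quadratic part, $B$ is cubic. The cubic part of $\bar\partial A$ is

$$
\sum_{i<i'}\sum_jc_{ii'}\big(u_{i'j}^{-1}-u_{ij}^{-1}\big)\langle[J_i,\partial J_{i'}],J_j\rangle.
$$

It contains no term $\langle[\partial J_i,J_{i'}],J_j\rangle$ with $i<i'$. Thus $B=0$, and then all $c_{ii'}$ vanish. Now $A=0$ by (3.7), applied with $\lambda_i=u_{ij}^{-1}$ for a fixed $j$.

In weight $(1,1)$, subtract an exact form so that $A$ is cubic. Then $B$ is cubic too. The cubic parts of $\bar\partial A$ and $\partial B$ contain two and one chiral currents, respectively. Both therefore vanish, and so do $A$ and $B$.

The conjugate weights are treated in the same way. ∎

### 3.3. Quantization

Choose $e\in GL_N$ with $\frac12e^T(\rho+\rho^T)e=1$, and write $g=\exp(e\phi)$ with $\phi\in U=\mathfrak g^N$. The quadratic part of $S$ is then $S_2$. Let $\mathfrak h=\mathfrak g^N$ act by left multiplication, and put

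$$
\mathcal O=C^\bullet(\mathfrak h)\otimes\mathcal V[[\hbar]],\qquad 
\mathcal L=\mathbb C\otimes_{\mathcal D}\mathcal O,\qquad 
\mathcal L_{\mathrm{pol}}=\mathbb C[x,\bar x]\otimes_{\mathcal D}\mathcal O.
$$

With $c$ the ghost of this action, $I_0=S-S_2+\int\langle\phi^*,c\cdot\phi\rangle$ solves the equivariant classical master equation.

**Definition 3.2.** A *quantization* is a singlet Maurer–Cartan element $I\in\mathcal L$ of weight $(0,0)$ which reduces to $I_0$ modulo $\hbar$.

All series in $I$ converge formally. To see this, give $\phi,\phi^*$ order one, and give $\hbar,c$ order two. Then $I$ has order at least three, while each further input of $q$ or $\mathsf N$ costs only two.

The choices of $e$ form an $O_N$-bundle over $\mathcal C$. By a family over $\mathcal C$ we mean an equivariant family over this bundle. By Lemma 2.2, its derivative along the fibers is exact. So the class $[v(I)]\in H^0(\mathcal L,d_I)$ is defined for each vector field $v$ on $\mathcal C$.

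**Lemma 3.3.** *Let $I$ be a quantization, or a family of them.*

1. *The cohomology $\mathcal A$ of $(\mathcal O,d_I)$ lies in degree zero and is a flat deformation of $\mathcal A_0$. We write $\mathcal S^{p,q}$ and $\mathcal X^{p,q}$ for its singlets and adjoints of weight $(p,q)$.*
2. *Consider integration,*
$$
H^{n+2}\big(\mathrm{DR}(\mathcal F\otimes\mathcal O)\big)\to H^n(\mathcal F\otimes_{\mathcal D}\mathcal O).
$$
*On adjoints it is bijective, also for singlet Maurer–Cartan elements with coefficients in $\mathcal F$. For $\mathcal F=\mathbb C$ or $\mathbb C[x,\bar x]$, it is bijective in weights $(p,q)\ne(0,0)$ with $p,q\geq0$. For these $\mathcal F$ in weight $(0,0)$, it is bijective when $n=-1$ and injective when $n=0$.*
3. *On singlets of weight $(0,0)$, we have $H^{\pm1}(\mathcal L)=0$ and an exact sequence*
$$
0\to\mathcal S^{1,1}\to H^0(\mathcal L)\to H^3(\mathfrak h)[[\hbar]]\to0.
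$$

*The same statements hold modulo $\hbar$.*

*Proof.* Work first modulo $\hbar$. The left action is simply transitive, so the formal Poincaré lemma identifies the Chevalley–Eilenberg cohomology with $\mathcal V^{\mathfrak h}$. The remaining differential is the Koszul differential of the equations of motion and their derivatives. These equations can be solved for all mixed derivatives, so the Koszul complex resolves $\mathcal A_0$. The homological perturbation lemma gives (1).

Because $\mathcal V/\mathbb C$ is free over $\mathcal D$, integration is a quasi-isomorphism modulo field-independent terms. The failure is measured by $H^\bullet(\mathfrak h)$ tensored with $H^{\le1}(\mathrm{DR}\,\mathcal F)$, which contains no adjoints. For the two stated algebras and the stated weights, it is one copy of $H^\bullet(\mathfrak h)$ in weight $(0,0)$. Finally, $H^n(\mathfrak h)=0$ for $n=1,2,4$, and $\mathcal S^{1,0}=\mathcal S^{0,1}=0$. The long exact sequence gives (2) and (3). ∎

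**Lemma 3.4.** *There is a family $I(\rho,k)$ of quantizations, regular on $\mathcal C$, for which $v\mapsto[v(I)]$ identifies vector fields with singlet classes of weight $(0,0)$ in $H^0(\mathcal L)$. The vector fields fixing $k$ correspond to $\mathcal S^{1,1}$. Every quantization is gauge equivalent to a member of this family with formal couplings.*

*Proof.* The obstructions to constructing the family lie in $H^1(\mathcal L)=0$. Classically, the derivatives in $\rho$ give a basis of $\mathcal S^{1,1}$. The derivatives in $k$ map to the Cartan cocycles of the $N$ factors, a basis of $H^3(\mathfrak h)$. This proves that $v\mapsto[v(I)]$ is bijective. The last assertion follows by adjusting the couplings and the gauge order by order.

It remains to arrange the assertion about $k$. We use a device from [BD04]. Choose a weight-graded resolution $\mathcal B\to\mathbb C$ by a non-unital commutative dg algebra which is free over $\mathcal D$. It is obtained by successively adjoining free $\mathcal D$-modules of generators. The $L_\infty$-algebra $\tilde{\mathcal L}=\mathcal B\otimes_{\mathcal D}\mathcal O$ is then a model for $\mathrm{DR}(\mathcal O)[2]$.

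Work in weight $(0,0)$. The field-independent part $Z\subset\tilde{\mathcal L}$ is central, with cohomology $H^\bullet(\mathfrak h)[2]$. The map $\tilde{\mathcal L}/Z\to\mathcal L$ is a surjective quasi-isomorphism on the graded pieces of the order filtration. We can therefore lift $I$ to an element $\tilde I$ whose curvature lies in $Z$. Let $\hat k\in H^3(\mathfrak h)[[\hbar]]$ be the class of this curvature.

Differentiating the curvature equation shows that the connecting map sends $[v(I)]$ to $v(\hat k)$. The kernel of that map is $\mathcal S^{1,1}$. Modulo $\hbar$ we have $d\hat k=dk$, after normalizing the Cartan cocycles. A formal reparametrization of the family thus arranges $d\hat k=dk$ exactly. ∎

We make all choices homogeneous under the scaling in which $\rho,k,\hbar,z_r,u_a$ have degree one and $\phi,\phi^*$ have degree one half.

### 3.4. The Beta Function and the Noether Current

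For $V=x\partial+\bar x\bar\partial$, the left side of (2.3) rescales the surface and restores the propagator. This is the renormalization group, as in [Cos11]. By Lemma 2.2, $d_IF_{x\partial}=d_IF_{\bar x\bar\partial}$, and this cocycle is translation invariant. The flow towards the infrared is the vector field $\beta$ determined by

$$
[\beta(I)]=-2\,[d_IF_{x\partial}]\in H^0(\mathcal L). \tag{3.8}
$$

Its first coefficient is the logarithmic divergence of the one-loop graphs, which does not depend on the regularization. Ghosts may be omitted in computing it. Indeed, by Whitehead's lemmas, an infinitesimal change of variables between invariant actions can be chosen invariant, and there are no left-invariant singlet vector fields.

The following known result is the only Feynman graph computation that we use.

**Theorem 3.5** ([DLSS21]; see also [Lev23, LW24]). *At the couplings of $S_\omega$, we have $\beta_1=h^\vee\sum_a\sigma_a\partial_a$. Equivalently,*

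$$
\beta_1(S)=2h^\vee\int\sum_{i,j}\frac{\langle J_i,J_j\rangle}{u_{ij}^2}.
$$

The normalization is that of the Ricci flow $\dot g=-\hbar\,\mathrm{Ric}$. For $N=1$ and $k=0$, it gives $\dot\rho=-\hbar h^\vee/2$.

We next construct the quantum current $K$. Let $I$ be any singlet Maurer–Cartan element, with coefficients in any $\mathcal F$. For $\xi\in\mathfrak g$, let $\iota_\xi$ be contraction of the ghost with the diagonal copy of $\xi$. Let $V_\xi$ be conjugation of the fields, with the sign for which $V_\xi I=-\mathrm{Lie}_\xi I$.

Contracting the Maurer–Cartan equation gives $d_I\iota_\xi I=\mathrm{Lie}_\xi I$. By Lemma 2.2, $F_{V_\xi}+\iota_\xi I$ is therefore a cocycle. Classically it generates the diagonal right action. Lemma 3.3(2) turns it into an adjoint class $K\in H^1(\mathrm{DR}(\mathcal F\otimes\mathcal O))$, whose sign we fix so that its classical limit is $\tau(\mathcal J)$. Define

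$$
\Omega(I)=\tfrac12\int\mathsf N_I[K\wedge K]\in H^0(\mathcal F\otimes_{\mathcal D}\mathcal O)\otimes\mathfrak g.
$$

This class is natural in $\mathcal F$. For a quantization $I$, Lüscher's identity is exactly the equation $\Omega(I)=0$.

## 4. The Proof of the Main Result

We first solve $\Omega=0$ and use the derivative of $\Omega$ to construct the stress tensors. We then build one dilation for each stress tensor and show that these dilations commute. The last two lemmas identify their leading terms and prove that (d) implies (a).

For arbitrary couplings and $z\in R$, flatness of $\mathcal J$ gives the classical identity

$$
d\,\tau(z\mathcal J)+\tfrac12[K\wedge K]=-\tau[\mathsf A_z\mathcal J^+,\mathcal J^-]. \tag{4.1}
$$

For $S_\omega$, with its own $z$, the right side vanishes identically because $\mathsf A_z$ preserves $W_+$.

**Lemma 4.1.** *Deform $S_\omega$ to first order by $\int fO$, where $f$ is any function and $O$ is a singlet polynomial in the undifferentiated $J_a$. Then the left side of (4.1) becomes $f\,Y_0(O)$, where*

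$$
Y_0(O)=\sum_au_a\Big[J_a,\frac{\partial O}{\partial J_a}\Big].
$$

*In particular, $Y_0\langle J_a,J_b\rangle=u_{ab}[J_a,J_b]$.*

*Proof.* The deformed equations of motion again express flatness of $\mathcal J$, once $X_r$ is changed by

$$
f\Big(\frac{\partial O}{\partial j_r^-}\,dx-\frac{\partial O}{\partial j_r^+}\,d\bar x\Big).
$$

Thus $\tau(w_j\,\delta\mathcal J^+)=f\,\partial O/\partial J_j$ and $\tau(w_i\,\delta\mathcal J^-)=-f\,\partial O/\partial J_i$. Invariance of $O$ gives $\tau[\mathcal J^+,\mathcal J^-]=0$, so $\tau(\mathcal J)$ is still the Noether current. Now vary the right side of (4.1), using self-adjointness and $\mathsf A_zw_a=u_aw_a$. ∎

**Lemma 4.2.** *There is a series $\hat\rho$, with regular coefficients, for which conditions (a) and (b) of Theorem 1.1 are equivalent.*

*Proof.* Over $\mathcal C$, lift $\mathcal J$ to a one-form $\hat{\mathcal J}$ of quantum operators with $\tau(\hat{\mathcal J})=K$. Every adjoint one-form of weight $(0,0)$ is $\tau(z\hat{\mathcal J})$ for a unique $z\in R[[\hbar]]$. By subtracting a multiple of $K$ we can arrange $z_1=0$. Hence (b) holds if and only if

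$$
\Phi(\rho,k,z):=d\,\tau(z\hat{\mathcal J})+\tfrac12\mathsf N[K\wedge K]\in\mathcal X^{1,1}
$$

vanishes for some such $z$. If the classical limit is $S_\omega$, Lemma 3.1(2) determines $z$ modulo $\hbar$.

At $\hbar=0$ and $\rho=\rho(\omega)$, the derivative of $\Phi$ in $\rho$ is $Y_0:\mathcal S^{1,1}\to\mathcal X^{1,1}$. It sends the basis $\langle J_i,J_j\rangle$ to the basis $u_{ij}[J_i,J_j]$, so it is invertible everywhere on $\mathcal M$. The formal implicit function theorem gives a unique solution $\rho=\hat\rho(\omega)$, with regular coefficients. Since $(k,z)$ are étale coordinates on $\mathcal M$, every solution with classical limit $S_\omega$ comes from a formal deformation $\omega'$. ∎

From now on, $I$ is the resulting family over $\mathbb K=\mathbb C[\mathcal M][[\hbar]]$.

**Lemma 4.3.** *There is a weight-preserving map $Y:\mathcal S\to\mathcal X$, linear over $\mathbb K$ and $\mathcal D$, with the following properties.*

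1. *Modulo $\hbar$, it agrees with $Y_0$ on singlets without derivatives.*
2. *If $O\in\mathcal S^{1,1}$ and $Y(O)$ is a total derivative, then $[\int O]=[v(I)]$ for a vector field $v$ on $\mathcal M$ which fixes $k$.*

*Proof.* Let $M$ be a weight-graded complex of $\mathbb K\otimes\mathcal D$-modules, and form the square-zero extension $\mathcal F=\mathbb K\oplus M$. A singlet cocycle $o\in M\otimes_{\mathcal D}\mathcal O$ of degree and weight zero gives a Maurer–Cartan element $I+o$. On adjoints of weight $(0,0)$ we have an exact sequence

$$
H^{-1}(\mathcal F\otimes_{\mathcal D}\mathcal O)\to H^{-1}(\mathcal L)\to H^0(M\otimes_{\mathcal D}\mathcal O)\to H^0(\mathcal F\otimes_{\mathcal D}\mathcal O)\to H^0(\mathcal L).
$$

By Lemma 3.1(2) and induction on the power of $\hbar$, the second term is spanned by $K$. The Noether current of $I+o$ lifts $K$, so the first map is surjective. Since $\Omega(I)=0$, the class $\Omega(I+o)$ has a unique preimage $y(o)$ in the middle term.

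The assignment $y$ is natural in $M$. Applying naturality to $M\oplus M$ and to scalar multiplication shows that $y$ is linear. It also kills coboundaries. Indeed, a coboundary lifts to a coboundary with coefficients in an acyclic complex surjecting onto $M$, and there the adjoint cohomology vanishes by Lemma 3.3(2).

Take $M$ free on one generator $f$ of the appropriate weight, and define $Y$ by

$$
y\Big(\int fO\Big)=\int f\,Y(O).
$$

Naturality under $f\mapsto\partial f$ and $f\mapsto\bar\partial f$ shows that $Y$ is $\mathcal D$-linear. The construction commutes with reduction modulo $\hbar$, so Lemma 4.1 gives (1).

For (2), Lemma 3.4 provides a variation $v$ of $\rho$ with $[v(I)]=[\int O]$. Take $M=\mathbb K$ and use naturality under $f\mapsto1$. We find that $v(\Phi)\equiv Y(O)$ modulo total derivatives. Hence

$$
v(\Phi)+d\,\tau(\dot z\hat{\mathcal J})=0
$$

for some $\dot z$ with $\dot z_1=0$. This says that $v$ is the derivative of $\hat\rho$ in the direction $\dot z$. ∎

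Let $E_+$ and $E_-$ be the modules of closed singlet one-forms of weights $(1,0)$ and $(0,1)$. By Lemma 3.3, they are also the singlet parts of $H^{-1}(\mathcal L)$ in these weights. Put $E=E_+\oplus E_-$.

**Lemma 4.4.** *The $\mathbb K$-module $E$ is free, with a basis lifting the $2N$ classical stress tensors. For each $\alpha\in E$, the form $Y\alpha$ is exact.*

*Proof.* We treat $E_+$. Consider the map on one-forms

$$
\bar Y:\ \mathcal S^{2,0}dx\oplus\mathcal S^{1,1}d\bar x\longrightarrow\big(\mathcal X^{2,0}dx\oplus\mathcal X^{1,1}d\bar x\big)\big/d\mathcal X^{1,0}.
$$

Modulo $\hbar$, its target has the basis $[J_i,J_{i'}]dx$, for $i<i'$, together with $[J_i,J_j]d\bar x$. By Lemma 4.1, $\bar Y$ is surjective modulo $\hbar$, with kernel spanned by the $T_i\,dx$. Therefore $\ker\bar Y$ is free, with a basis lifting these forms.

Next, $Y$ is injective on $\mathcal S^{2,1}$. It suffices to check this modulo $\hbar$. The images

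$$
Y\partial\langle J_i,J_j\rangle=u_{ij}\,\partial[J_i,J_j]
$$

have independent quadratic parts. The images of the remaining basis elements $C_{ii'j}$ are cubic, and they are independent by (3.7).

If $\alpha\in\ker\bar Y$, then $Y(d\alpha)=d(Y\alpha)=0$, so $d\alpha=0$. Thus $\ker\bar Y\subset E_+$. Conversely, Lemma 3.1(3) shows that every element of $E_+$ agrees modulo $\hbar$ with an element of $\ker\bar Y$. Subtracting and iterating gives equality. ∎

This proves that (a) implies (c). We represent an element $T\,dx+\Theta\,d\bar x$ of $E_+$ by cocycles $T,\Theta\in\mathcal O$ and an element $p\in\mathcal O^{-1}$ with $d_Ip=\partial\Theta-\bar\partial T$. The corresponding symmetry is $\int p$. For a polynomial $\xi(x)$,

$$
d_I\int\xi p=-\int\xi'\,\Theta. \tag{4.2}
$$

We now allow symmetries to move the couplings. Over $\mathcal M$ the basis $w_i$ is orthogonal. Taking square roots order by order in $\hbar$, we can thus reduce the bundle of frames $e$ to the finite group $\{\pm1\}^N$. Vector fields on $\mathcal M$ then act on $\mathcal L_{\mathrm{pol}}$ by derivations.

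Form the semidirect product of the vector fields fixing $k$ with the singlet part of $\mathcal L_{\mathrm{pol}}$, and twist by $I$. Its cocycles of degree $-1$ are the pairs $(v,L)$ with

$$
v(I)+d_IL=0.
$$

Their classes form a Lie algebra, with bracket

$$
[(v,L),(v',L')]=\big([v,v'],\ vL'-v'L+q''(I)(L,L')\big).
$$

We call $v$ the *anchor* of $(v,L)$. Let $\mathfrak a$ consist of the classes of weight $(0,0)$ having a representative with coefficients of degree at most one in $x,\bar x$. Let $P=F_\partial+F_{\bar\partial}\in E$.

**Lemma 4.5.** *The module $\mathfrak a$ is a Lie algebra acting on $E$, and $L\mapsto L\cdot P$ is an isomorphism $\mathfrak a\to E$. The preimages of $F_\partial$ and $F_{\bar\partial}$ both have anchor $\beta/2$. In particular, Theorem 1.1(2) holds.*

*Proof.* Let $\mathcal L_{\le n}$ be the subcomplex with coefficients of degree at most $n$, including the vector fields in $\mathcal L_{\le0}$. For $n\geq1$,

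$$
\mathcal L_{\le n}/\mathcal L_{\le n-1}=\bigoplus_{m+m'=n}x^m\bar x^{m'}\mathcal L.
$$

By Lemmas 3.1 and 3.3, $H^{-2}(\mathcal L)$ vanishes in positive weights, and the singlet part of $H^{-1}(\mathcal L)$ vanishes in total weight two. These vanishings pass from the classical complex to the quantum one by completeness in $\hbar$.

The first vanishing makes each map $H^{-1}(\mathcal L_{\le n})\to H^{-1}(\mathcal L_{\le n+1})$ injective in the weights considered. The second gives $H^{-1}(\mathcal L_{\le2})=\mathfrak a$ in weight $(0,0)$, and $H^{-1}(\mathcal L_{\le1})=E$ in weights $(1,0)$ and $(0,1)$. Since the bracket adds polynomial degrees, $[\mathfrak a,\mathfrak a]\subset\mathfrak a$ and $[\mathfrak a,E]\subset E$.

By Lemma 2.2, $L\cdot P$ is obtained by applying $\partial_x+\partial_{\bar x}$ to the coefficients of $L$. It is therefore the middle map in the exact sequence of weight $(0,0)$

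$$
H^{-1}(\mathcal L_{\le0})\to\mathfrak a\to E\to H^0(\mathcal L_{\le0}).
$$

The first term vanishes by Lemmas 3.3 and 3.4, because $\mathcal M\to\mathcal C$ is an immersion. By (4.2), the last map sends $T\,dx+\Theta\,d\bar x$ to $-[\int\Theta]$. Lemma 4.4 says that $Y\Theta$ is a total derivative, so this class vanishes by Lemma 4.3(2). The same argument applies to $E_-$.

Finally, the preimage of $F_\partial$ has the form $(v,F_{x\partial}+L_0)$ with $L_0$ translation invariant. Equation (3.8) gives $v=\beta/2$, and likewise for $F_{\bar\partial}$. ∎

**Lemma 4.6.** *There is a basis $P_a$ of $E$, lifting the $T_a$, such that $P=\sum_aP_a$ and the elements $L_a\in\mathfrak a$ defined by $L_a\cdot P=P_a$ commute.*

*Proof.* Start with any basis lifting the $T_a$ and compatible with $E_\pm$. Let $L'_a$ be the corresponding basis of $\mathfrak a$. Each element of $\mathfrak a$ acts on $E$ as $v+m$, where $v$ is its anchor and $m$ is a matrix. The classical currents have $\Theta=0$, so every anchor is divisible by $\hbar$.

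Modulo $\hbar$, the element $L'_a$ is the symmetry with current $xT_a\,dx$ or $\bar xT_a\,d\bar x$. Since $\delta_bT_a=0$ for $b\ne a$, it kills the other basis vectors. By (3.5), $P$ reduces to the sum of the basis vectors. Hence $L'_a$ reduces to the $a$-th diagonal matrix unit.

Consider $L_*=\sum_aaL'_a$. It reduces to $m_0=\mathrm{diag}(1,\dots,2N)$. A change of basis by $1+\hbar^nZ$ changes its matrix by $\hbar^n[m_0,Z]$ modulo $\hbar^{n+1}$. We can therefore make its matrix diagonal order by order. The resulting lines are unique and are compatible with $E_\pm$.

We claim that every element of $\mathfrak a$ is now diagonal. Suppose that all off-diagonal parts are divisible by $\hbar^n$, with $n\geq1$. Let $L\in\mathfrak a$ have off-diagonal part $\hbar^nZ$. The bracket $[L_*,L]$ acts by zero modulo $\hbar$, so it lies in $\hbar\mathfrak a$ by Lemma 4.5. Its off-diagonal part is thus divisible by $\hbar^{n+1}$. But that part is $\hbar^n[m_0,Z]$ modulo $\hbar^{n+1}$. Hence $Z$ is divisible by $\hbar$, and induction proves the claim.

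Let $P_a$ be the components of $P$ in these lines. Since $L_a$ preserves each line and $L_a\cdot P=P_a$, we have $L_a\cdot P_b=\delta_{ab}P_a$. Therefore $[L_a,L_b]\cdot P=0$, and Lemma 4.5 gives $[L_a,L_b]=0$. ∎

Write the anchor of $L_a$ as $\sigma_a\hbar h^\vee v_a$. The $v_a$ commute, fix $k$, and have regular coefficients. By Lemma 4.5,

$$
\hbar h^\vee\sum_iv_i=\tfrac12\beta=-\hbar h^\vee\sum_jv_j.
$$

This gives both identities in Theorem 1.1(3). The next lemma completes the proof of that part.

**Lemma 4.7.** *We have $v_a=\partial_a+O(\hbar)$.*

*Proof.* We treat a chiral index $i$. Represent $P_i$ by $(p,T,\Theta)$ as in (4.2), choosing the cocycle $\Theta$ divisible by $\hbar$. Let

$$
O=\sum_{l,j}\theta_{lj}\langle J_l,J_j\rangle
$$

be the classical limit of $\Theta/\hbar$. We show that $\theta_{lj}=0$ for $l\neq i$.

Fix $l\ne i$, and put $B=q''(I)(P_l,\int x^2p)$. Modulo $\hbar$, this is a cocycle whose current is $\delta_l(x^2T_i)\,dx=0$. Thus $B=d_IB_1+\hbar B_2$. On the other hand, (4.2) gives

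$$
d_IB=\pm2\,q''(I)\Big(P_l,\int x\Theta\Big).
$$

Dividing by $\hbar$, we see that $\int x\,\delta_lO$ is classically exact. By Lemma 3.3(2), it vanishes in $\mathbb C[x,\bar x]\otimes_{\mathcal D}\mathcal A_0$.

Discard terms of degree at least three in the currents. The remaining singlets contain, as a direct summand, the free $\mathcal D$-module on the $\langle J_{i'},J_j\rangle$. By (3.6), the component of $\int x\,\delta_lO$ in this summand is $-\int\sum_j\theta_{lj}\langle J_l,J_j\rangle$. Hence $\theta_{lj}=0$.

So the leading term of the anchor of $L_i$ involves only the operators $\langle J_i,J_j\rangle$ with that value of $i$. These anchors sum to $\beta/2$. Theorem 3.5 now forces

$$
O=h^\vee\sum_j\frac{\langle J_i,J_j\rangle}{u_{ij}^2}.
$$

By (3.3), $\int O=h^\vee\partial_iS_\omega$. For an antichiral index $j$, the same argument gives $h^\vee\int\sum_i\langle J_i,J_j\rangle/u_{ij}^2=-h^\vee\partial_jS_\omega$. ∎

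**Lemma 4.8.** *Condition (d) of Theorem 1.1 implies condition (a).*

*Proof.* Let $I'$ satisfy (d), say for a chiral index $l$. Projecting the conserved current to its singlet component of weight $(1,0)$, we obtain a cocycle $P'$ lifting the classical symmetry $\delta_l$.

Suppose that the couplings of $I'$ agree modulo $\hbar^n$ with those of $I(\omega')$, where $n\geq1$ and $\omega'$ has exactly the same $k$ as $I'$. Write $I'=I(\omega')+\hbar^n\dot I$. By Lemma 3.4, the classical class of $\dot I$ is $\int O$ for some $O=\sum\theta_{ij}\langle J_i,J_j\rangle$.

Modulo $\hbar^n$, the element $P'$ is a cocycle for $I(\omega')$. Every classical class of this weight lifts, by Lemmas 3.1(3) and 4.4. Hence $P'=P''+\hbar^nB$, where $P''$ is a cocycle for $I(\omega')$. The coefficient of $\hbar^n$ in $d_{I'}P'=0$ now says that $\delta_lO$ is a total derivative.

Compare (3.6) with (3.4). We find that $\theta_{ij}u_{ij}^2-\theta_{lj}u_{lj}^2$ is independent of $j$ for every $i$. Thus

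$$
\theta_{ij}=\frac{c_i-c_j}{u_{ij}^2}
$$

for some numbers $c_a$. By (3.3), a change of $\omega'$ of order $\hbar^n$, at fixed $k$, removes this discrepancy. Induction on $n$ gives (a). ∎

Since (c) implies (d), this completes the proof of Theorem 1.1.

*Proof of Corollary 1.2.* Expand the closed forms dual to the $v_a$ as

$$
d(\hat\Pi_a-\hat\Pi_{2N})=\sum_{n\ge0}\hbar^n\alpha_a^{(n)}.
$$

Our choices are homogeneous, and the lines in Lemma 4.6 are unique. So $\alpha_a^{(n)}$ is homogeneous of degree $1-n$.

The Euler vector field $\mathsf E$ is tangent to the locus $k=0$. For $n\ge2$, Cartan's formula there gives $\alpha_a^{(n)}=df_a$, where $f_a=\iota_{\mathsf E}\alpha_a^{(n)}/(1-n)$ is regular. The formal automorphism $\exp(-\hbar^n\sum_af_a\partial_a)$ removes these terms and preserves homogeneity. Applying such automorphisms successively for $n=2,3,\dots$ proves the corollary. ∎
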